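\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\Prob}{\mathbf{P}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title[A normal continued fraction]
{The continued fraction of $\tan(\sqrt3)/\sqrt3$ is normal}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11J70; Secondary 11K50, 11J61, 37A44.}
\keywords{Bruhat--Tits tree, continued fractions, entropy, exponential
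function, Gauss--Kuzmin law, Hermite approximations, normal numbers.}

\begin{abstract}
We prove that $\tan(\sqrt3)/\sqrt3$ and $\tanh(\sqrt3)/\sqrt3$ have normal
continued fractions: each finite block of partial quotients occurs with the
frequency given by the Gauss measure. These numbers come from values of the
exponential function at points on the boundary of its $3$-adic disk of
convergence. The corresponding Hermite approximations trace a walk in the
$3$-adic tree, and we show that this walk has maximal entropy.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

Much of what is known about continued fractions of classical transcendental
constants rests on Lambert's formula
\begin{equation}
\label{eq:lambert}
 z\coth z=z\,\frac{e^{2z}+1}{e^{2z}-1}
 =1+\cfrac{z^2}{3+\cfrac{z^2}{5+\cfrac{z^2}{7+\cdots}}}\ .
\end{equation}
If $z^2=1/b$ for a positive integer $b$, the right side is
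$[1,3b,5,7b,\dots]$. Hurwitz's theory gives similar patterns for negative $b$,
and recovers Euler's expansion of $e$ (see \cite{Pe}).

A typical real number behaves quite differently. For a finite word $B$ of
positive integers, let $J(B)\subset[0,1]$ be the closure of the set of numbers
whose continued fraction begins with $[0,B]$, and put
\[
 \mu(B)=\frac1{\log2}\int_{J(B)}\frac{dx}{1+x}.
\]
The continued fraction $[a_0,a_1,a_2,\dots]$ is \emph{normal} if, for every
$B$, the number of occurrences of $B$ in $a_1\cdots a_k$ is $\mu(B)k+o(k)$.
Almost every real number has this property, and examples can be built by
concatenation \cite{AKS}. We know of no earlier example among the values of
classical functions at algebraic points.

Roy \cite{Ro} proposed an adelic explanation for the good approximation
properties of the numbers of Euler and Hurwitz: for them, the exponential
series diverges at every finite place. For $e^\alpha$ this means that
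$|\alpha|_v\ge p^{-1/(p-1)}$ for all primes $p$ and all places $v\mid p$.
Under this condition, with $\alpha$ rational or imaginary quadratic, he proves
a measure of approximation to $e^\alpha$ which is optimal up to a power of a
logarithm \cite[Proposition~1.1]{Ro}. He leaves aside the shape of the
corresponding continued fractions.

When $\alpha=2z$ and $z^2$ is a non-zero rational number, Roy's condition says
exactly that $3/z^2$ is an integer. If $3$ divides this integer, we are in the
classical case above. If not, $2z$ lies on the boundary of the $3$-adic disk of
convergence. Our result settles this remaining case.

\begin{theorem}
\label{thm:normal}
Let $b$ be an integer not divisible by $3$, and let $z\in\bC$ with $z^2=3/b$.
Then the continued fraction $[a_0,a_1,\dots]$ of the real number $z\coth z$ is
normal. However, $\liminf_{k\to\infty}(a_1\cdots a_k)^{1/k}$ is strictly larger
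than Khinchin's constant.
\end{theorem}

Taking $b=\mp1$ and passing to reciprocals, we find that
\[
 \frac{\tan\sqrt3}{\sqrt3}
 \quad\text{and}\quad
 \frac{\tanh\sqrt3}{\sqrt3}=[0,1,1,5,2,2,3,1,3,13,5,17,\dots]
\]
have normal continued fractions. By a theorem of Vandehey \cite{Va}, normality
is preserved by all non-constant homographies with rational coefficients. So
it also holds for $\sqrt3\tan\sqrt3$ and $\sqrt3\tan(\sqrt3/2)$, for instance.

The method stops at the boundary. It says nothing about a number such as $e^3$,
for which the series converges $3$-adically, and it does not prove the
logarithmic lower bounds conjectured in \cite[\S1]{Ro}.

Throughout, $\Prob$ and $\Ex$ denote probability and expectation, and
congruences between polynomials are meant coefficient by coefficient.

\section{Statement of the main result}
\label{sec:result}

\subsection{The $3$-adic tree}
We use the tree of $\PGL_2(\bQ_3)$, described in \cite[Chapter~II]{Se}. Its
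vertices are the balls $c+3^\nu\bZ_3$ with $c\in\bQ_3$ and $\nu\in\bZ$. Each
ball is joined to its three maximal proper sub-balls. We put $o=\bZ_3$ and
$|v|=\dist(o,v)$. The group $\PGL_2(\bQ_3)$ acts by isometries, affine maps
acting on balls in the obvious way, and the stabilizer of $o$ is the image of
$\GL_2(\bZ_3)$.

The ends of the tree are the points of $\bP^1(\bQ_3)$, on which the group acts
by homographies. For an end $x$, let $[x]_i$ be the vertex at distance $i$ from
$o$ on the ray $[o,x)$. To know $[x]_i$ is to know the image of $x$ in
$\bP^1(\bZ/3^i\bZ)$. We write $\bar x\in\{0,1,-1,\infty\}$ for this image when
$i=1$. Finally, we put
\[
 D=\begin{pmatrix}3&0\\0&1\end{pmatrix}
 \quad\text{and}\quad
 T^t=\begin{pmatrix}1&t\\0&1\end{pmatrix}.
\]

\subsection{Hermite approximations}
Fix $b$ and $z$ as in Theorem \ref{thm:normal}, and define
\begin{equation}
\label{eq:M}
 M(t)=D\begin{pmatrix}0&1/b\\1&-2t-1\end{pmatrix},
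 \qquad
 W_n=M(n-1)\cdots M(1)M(0).
\end{equation}
Thus $M(t)$ is the homography $x\mapsto z^2/(x-2t-1)$. The point
$W_n^{-1}(\infty)$ is the fraction \eqref{eq:lambert} cut after the partial
denominator $2n-1$. Up to a fixed change of coordinates, these are the diagonal
Hermite approximations to $(1,e^{2z})$. We record the $3$-adic position of
$W_n$ by the vertex
\[
 w_n=W_n\,o.
\]

\subsection{Statement of the main result}
We write $H$ for Shannon entropy, computed with logarithms in base $3$. There
are $4\cdot3^{i-1}$ vertices at distance $i\ge1$ from $o$, so the last
assertion below says that $w_n$ is essentially as spread out as its size
allows.

\begin{theorem}
\label{thm:main}
For each $n\ge0$, the distance $|w_n|$ is at most the number of digits $1$ in
the ternary expansion of $n$. Moreover, if $n$ is chosen uniformly at random in
$\{1,\dots,N\}$, then, as $N\to\infty$,
\[
 \Ex|w_n|\gg\log N
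 \quad\text{and}\quad
 H(w_n)\ge \Ex|w_n|-o(\log N).
\]
\end{theorem}

In Section \ref{sec:ultra}, we show that the product of three consecutive
matrices $M(t)$ has the same shape as $M(t)$. This is an elementary form of
Dwork's Frobenius structure for the Bessel equation and of its dependence on
the order \cite{Dw1,Dw2}, although we use none of that theory. It expresses
$w_n$ as the position of a walk driven by the ternary digits of $n$. In
Section~\ref{sec:walks}, we show that the walk driven by a random $t\in\bZ_3$
converges to an end $X(t)$.

The heart of the proof is Section \ref{sec:entropy}, which relies on the
preliminaries of Section~\ref{sec:prelim}. The ends $X(t)$ and $X(t+1)$ have
the same law, and the recurrence passes from one to the other essentially by
adding $t$. On the other hand, the walk moves at most one step for every three
digits on average, so $X(t)$ retains only part of the information in $t$. We
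deduce that adding $t$ would increase the entropy of $X(t)$ if it were not
already maximal. The use of entropy growth under convolution is modelled on
Hochman \cite{Ho} and Hochman--Solomyak \cite{HS}; see also \cite{LMP}. Here the
recurrence takes the place of their separation hypothesis.

In Section \ref{sec:cf}, we cut the continued fraction of $z\coth z$ into blocks
by Hurwitz's method. The $n$-th block is usually one large partial quotient
followed by the expansion of a fraction with denominator at most $3^{|w_n|}$.
By Section \ref{sec:fractions}, few fractions with a given denominator have
atypical statistics, and Theorem \ref{thm:normal} follows. David and Shapira
\cite{DS} have likewise used maximal entropy to study the continued fractions
of rational numbers.

\section{Ultrametric estimates}
\label{sec:ultra}

Let $\cU$ be the set of matrices $U\in\GL_2(\bZ_3[t])$ such that
$U(t)\equiv U(0)T^t\pmod 3$ and such that the lower left entry of $U(0)$ is a
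unit. For each of them, there is a unique $e=e(U)\in\{0,1,2\}$ such that
\begin{equation}
\label{eq:U}
 U(t)\equiv\begin{pmatrix}\alpha&\beta\\ \gamma&0\end{pmatrix}T^{t-e-1}
 \pmod 3
\end{equation}
with $\alpha\in\bZ_3$ and $\beta,\gamma\in\bZ_3^\times$. The matrix $M$ of
\eqref{eq:M} is $DU$ for some $U\in\cU$. From here to the end of Section
\ref{sec:entropy}, all implied constants are absolute.

\begin{lemma}
\label{lem:renorm}
To each $U\in\cU$ we can attach $U'\in\cU$, a constant matrix
$G_0\in\GL_2(\bZ_3)$, and matrices $G_1\in D\cdot\GL_2(\bZ_3[t])$ and
$G_2\in\GL_2(\bZ_3[t])$ such that, up to scalars,
\begin{equation}
\label{eq:renorm}
\begin{aligned}
 DU(3t+e)\,G_0&=G_1(t),\\
 DU(3t+e+1)\,G_1(t)&=G_2(t),\\
 DU(3t+e+2)\,G_2(t)&=G_0\,DU'(t).
\end{aligned}
\end{equation}
Moreover, for each $t\in\bZ_3$, the following holds modulo $3$: the matrix
$G_0$ fixes $0$ and sends $\infty$ to $1$, the matrix $D^{-1}G_1(t)$ fixes
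$\infty$, and $G_2(t)$ sends $\infty$ to $0$.
\end{lemma}

\begin{proof}
With the notation of \eqref{eq:U}, put
\[
 G_0=\begin{pmatrix}1&0\\1&-\beta/\gamma\end{pmatrix},\quad
 S(t)=U(3t+e)G_0,\quad
 V(t)=\tfrac13\,DU(3t+e+1)D.
\]
Modulo $3$, the matrix $S(t)$ is constant and upper triangular, with both
diagonal entries equal to $\beta$. So it fixes $\infty$ and commutes with
$T^t$ modulo $3$. The lower right entry of $U(t)$ is $\gamma(t-e-1)+3f(t)$ for
some $f\in\bZ_3[t]$. It follows that $V\in\GL_2(\bZ_3[t])$ and that
\[
 V(t)\equiv\begin{pmatrix}0&\beta\\ \gamma&\gamma t+f(e+1)\end{pmatrix}
 \equiv V(0)T^t \pmod 3.
\]
We define $G_1=DS$, $G_2=VS$ and
\[
 U'(t)=(D^{-1}G_0^{-1}D)\,U(3t+e+2)\,V(t)S(t).
\]
Then \eqref{eq:renorm} and the last assertion hold. The matrix
$D^{-1}G_0^{-1}D$ belongs to $\GL_2(\bZ_3)$ and is diagonal modulo $3$. Hence
$U'\in\GL_2(\bZ_3[t])$ and $U'(t)\equiv U'(0)T^t\pmod 3$. Finally, modulo $3$,
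the matrix $V(0)S(0)$ sends $\infty$ to $0$, while the only point that $U(e+2)$
sends to $\infty$ is $-1$. So $U'(0)$ does not fix $\infty$ modulo $3$, and
$U'\in\cU$.
\end{proof}

Starting from $U_0=U$, we put $U_{j+1}=U_j'$ and $e_j=e(U_j)$, and we denote by
$G^{(j)}_d$ the matrices attached to $U_j$. Each $t\in\bZ_3$ has \emph{digits}
$d_j\in\{0,1,2\}$ and \emph{tails} $t_j\in\bZ_3$, defined by
\[
 t_0=t,\qquad t_j=3t_{j+1}+e_j+d_j\quad(j\ge0).
\]
To know $d_0,\dots,d_{k-1}$ is to know $t$ modulo $3^k$. We set
\[
 P_k(t)=G^{(0)}_{d_0}(t_1)\,G^{(1)}_{d_1}(t_2)\cdots G^{(k-1)}_{d_{k-1}}(t_k).
\]
The relations \eqref{eq:renorm} reproduce the addition of $1$ with its carry.
So, in $\PGL_2(\bQ_3)$,
\begin{equation}
\label{eq:shift}
 P_k(t+1)=DU(t)\,P_k(t)
 \quad\text{unless}\quad d_0=\cdots=d_{k-1}=2.
\end{equation}

\begin{lemma}
\label{lem:factor}
Let $U\in\cU$ and $K\in\GL_2(\bZ_3[t])$, and fix $d_0,\dots,d_{k-1}$. There
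exist $g\in\GL_2(\bQ_3)$ and $K'\in\GL_2(\bZ_3[t])$ such that
\[
 K(t)P_k(t)=g\,K'(t_k)
\]
for all $t$ with these first digits. We may take $K'\equiv1\pmod3$ if
$d_{k-1}=0$, and $K'\equiv1\pmod 9$ if $d_{k-2}=d_{k-1}=0$.
\end{lemma}

\begin{proof}
Suppose first that $k=1$, and write $K(3t_1+e+d_0)=K(e+d_0)K_1(t_1)$. Then
$K_1\equiv1\pmod 3$, and even $K_1\equiv1\pmod9$ if $K\equiv1\pmod3$. According
as $d_0$ is $0$, $1$ or $2$, we take for $K'$ the matrix
\[
 G_0^{-1}K_1G_0,\qquad (D^{-1}K_1D)(D^{-1}G_1)\qquad\text{or}\qquad K_1G_2.
\]
All three belong to $\GL_2(\bZ_3[t])$. The general case follows by induction.
\end{proof}

\section{Walks in the tree}
\label{sec:walks}

We now choose $t\in\bZ_3$ at random according to Haar measure. For each $k$,
the variables $d_0,\dots,d_{k-1},t_k$ are independent and uniformly
distributed. Let $\cF_k$ be the $\sigma$-algebra generated by $t$ modulo $3^k$.

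The \emph{walk} attached to $U\in\cU$ and $K\in\GL_2(\bZ_3[t])$ is the random
sequence of vertices
\[
 v_k=K(t)P_k(t)\,o\qquad(k\ge0).
\]
It starts at $o$. The distance from $v_k$ to $v_{k+1}$ is $1$ if $d_k=1$, and
$0$ otherwise. We call the walk \emph{reduced} if $K\equiv1\pmod 9$.

Lemma \ref{lem:factor} gives the following \emph{Markov property}. The vertex
$v_k$ is $\cF_k$-measurable. On each atom of $\cF_k$, there is a constant
matrix $g$ such that $v_{k+j}=g\,v'_j$ for all $j\ge0$, where $(v'_j)$ is the
walk attached to $(U_k,K')$ and driven by $t_k$. This new walk is reduced if
$d_{k-2}=d_{k-1}=0$. The same holds when $k$ is replaced by an almost surely
finite stopping time.

\begin{lemma}
\label{lem:escape}
There is a constant $c>0$ such that every walk satisfies
$\Prob(|v_k|\le k/24)\ll e^{-ck}$.
\end{lemma}

\begin{proof}
For $g\in\PGL_2(\bQ_3)$ and an end $x$, let $\sigma(g,x)$ be the value of
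$|g[x]_i|-i$ for large $i$. We have
\[
 \sigma(g,x)\le|go|
 \quad\text{and}\quad
 \sigma(gg',x)=\sigma(g,g'x)+\sigma(g',x).
\]
Moreover $\sigma(g,x)=0$ if $g$ fixes $o$, while $\sigma(D,x)$ is $-1$ if
$\bar x=\infty$, and $1$ otherwise. Define $\psi(x)$ to be $3/4$, $1/2$ or $0$
according as $\bar x$ is $0$, $\pm1$ or $\infty$. The last assertion of Lemma
\ref{lem:renorm} gives the following lower bounds for
$\sigma(G_d,x)+\psi(G_dx)$, where $G_d$ is evaluated at any point of $\bZ_3$.
\[
\begin{array}{c|ccc}
 &d=0&d=1&d=2\\ \hline
 \bar x=0&3/4&7/4&0\\
 \bar x=\pm1&0&7/4&0\\
 \bar x=\infty&1/2&-1&3/4
\end{array}
\]
The mean of each row is $\psi(x)+1/12$.

Fix $t_k$. Put $g_j=G^{(j)}_{d_j}(t_{j+1})$, $x_k=0$ and $x_j=g_jx_{j+1}$, and
reveal the digits in the order $d_{k-1},\dots,d_0$. Both $t_{j+1}$ and
$x_{j+1}$ are known before $d_j$ is revealed. So the increments
$\sigma(g_j,x_{j+1})+\psi(x_j)-\psi(x_{j+1})$ are bounded and have conditional
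mean at least $1/12$. Their sum is at most $\sigma(P_k(t),0)+1\le|v_k|+1$. The
conclusion follows from the Azuma--Hoeffding inequality.
\end{proof}

By the Borel--Cantelli lemma, $|v_k|\to\infty$ almost surely, so the walk
converges to an end $X=X(t)$. We have $X=K(t)\rho_U(t)$, where $\rho_U(t)$ is
the limit of $P_k(t)o$. The definition of $P_k$ and \eqref{eq:shift} give,
almost surely,
\begin{equation}
\label{eq:rho}
 \rho_U(t)=G_{d_0}(t_1)\,\rho_{U'}(t_1)
 \quad\text{and}\quad
 \rho_U(t+1)=DU(t)\,\rho_U(t).
\end{equation}

\begin{lemma}
\label{lem:return}
If $K\equiv1\pmod 3$, then $1/3\le\Prob(\bar X=0)\le2/3$. Moreover, for every
walk and every almost surely finite stopping time $\tau$, the distance $r$ from
$v_\tau$ to the ray $[o,X)$ satisfies $\Ex\,r\ll1$.
\end{lemma}

\begin{proof}
Suppose that $K\equiv1\pmod3$, fix $t_1$, and put $x=\rho_{U'}(t_1)$. If
$\bar x=\infty$, then $d_0=2$ gives $\bar X=0$ and $d_0=0$ gives $\bar X\neq0$.
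Otherwise, $d_0=1$ gives $\bar X=0$ and $d_0=2$ gives $\bar X\ne0$. This proves
the first assertion. In particular, $\bar X$ takes no value with probability
above $2/3$.

For an arbitrary walk, we condition on $d_0=0$ and use Lemma \ref{lem:factor}.
We find that $\bar X$ takes no value with probability above $8/9$. If the walk
visits a vertex $v\neq o$, then either $[X]_1$ lies between $o$ and $v$, or
$v_k=o$ for some $k\ge|v|$. By Lemma \ref{lem:escape}, there is therefore an
absolute integer $R_0\ge1$ such that a given vertex $v$ with $|v|=R_0$ is
visited with probability at most $9/10$.

A walk that visits a vertex $v$ must first visit all vertices between $o$ and
$v$, in order. Applying the Markov property at every $R_0$-th of them, we see
that $v$ is visited with probability at most $(9/10)^{\lfloor|v|/R_0\rfloor}$.
Finally, if $r\ge l$, then after time $\tau$ the walk visits the vertex at
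distance $l$ from $v_\tau$ on the path to $o$. So
$\Prob(r\ge l)\le(9/10)^{\lfloor l/R_0\rfloor}$.
\end{proof}

\section{Preliminaries on entropy}
\label{sec:prelim}

The $\sigma$-algebras on which we condition are generated by countable
partitions, which we treat as discrete random variables. We denote by
$h(Y\mid\cG)$ the entropy of the conditional law of $Y$ given $\cG$. It is a
$\cG$-measurable random variable with mean $H(Y\mid\cG)$. We write
$I(Y;Y'\mid\cG)=H(Y\mid\cG)-H(Y\mid Y',\cG)$ for mutual information, and we use
the chain rules for $H$ and $I$ freely.

Gibbs' inequality states that
\begin{equation}
\label{eq:gibbs}
 H(Y)\le-\Ex\log_3 p(Y)+\log_3\sum_y p(y)
\end{equation}
for any positive weights $p(y)$. In the tree we have $\sum_v9^{-|v|}=5/3$. So
any two random vertices $u,v$ satisfy
\begin{equation}
\label{eq:close}
 H(u\mid v)\le2\,\Ex\dist(u,v)+1.
\end{equation}
We will combine this with a geometric remark: if two vertices each move $m$
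steps towards the same end, their distance does not increase.

\begin{lemma}
\label{lem:cyclic}
For each $m\ge1$, there exists $\eta>0$ with the following property. Let $x,y$
be random elements of $\bZ/3^m\bZ$ and let $\lambda$ be a unit of this ring. If
\[
 I(x;y)\le\eta,\quad I(x+\lambda y;y)\le\eta
 \quad\text{and}\quad H(y\bmod3)\ge1/30,
\]
then $H(x)\ge m-1$.
\end{lemma}

\begin{proof}
Otherwise, by compactness, there is an example with $H(x)\le m-1$ in which $x$
and $x+\lambda y$ are both independent of $y$, and $y$ takes two values
$y_1\not\equiv y_2\pmod3$ with positive probability. Then $x+\lambda y_1$ and
$x+\lambda y_2$ have the same law. Since $\lambda(y_1-y_2)$ generates
$\bZ/3^m\bZ$, the law of $x$ is uniform, a contradiction.
\end{proof}

\section{An entropy computation}
\label{sec:entropy}

For the limit $X$ of a walk, we abbreviate $[X]_i$ to $X_i$. Let $h_m$ be the
infimum of $H(X_m)$ over all reduced walks. Clearly $h_m\le m+1$. The goal of
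this section is the following result.

\begin{proposition}
\label{prop:entropy}
We have $h_m/m\to1$ as $m\to\infty$.
\end{proposition}

We first show that the lower bound $h_m$ persists at every depth, even after
conditioning on digits which the walk has used before reaching that depth.

\begin{lemma}
\label{lem:local}
Consider a reduced walk, and integers $i,j,m\ge1$ such that
$\Ex\max(|v_j|-i,0)\le1$. For each event $A$ determined by $X_i$ and $\cF_j$,
we have
\[
 \Ex\big(\one_A\,h(X_{i+m}\mid X_i,\cF_j)\big)\ge\Prob(A)\,h_m-O(\sqrt m).
\]
\end{lemma}

\begin{proof}
Put $R=\lceil\sqrt m\rceil$. Let $\tau_0$ be the first time $k\ge j$ with
$|v_k|\ge i+R$, and let $\tau$ be the first time $k\ge\tau_0+2$ with
$d_{k-2}=d_{k-1}=0$. Then $\Ex(\tau-\tau_0)\ll1$. With $r$ as in Lemma
\ref{lem:return}, the distance $L=\dist(v_\tau,X_i)$ satisfies
\[
 L\le\big||v_\tau|-i\big|+2r\le R+\max(|v_j|-i,0)+(\tau-\tau_0)+2r,
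\]
so $\Ex L\ll R$.

On each atom of $\cF_\tau$ we have $X=gX'$, where $go=v_\tau$ and $X'$ is the
limit of a reduced walk. The vertices $gX'_m$ and $X_{i+m}$ are obtained from
$v_\tau$ and $X_i$ by moving $m$ steps towards $X$. So their distance is at most
$L$. Put $f=h(X_{i+m}\mid X_i,\cF_\tau)$, so that $0\le f\le m$. Applying
\eqref{eq:close} twice on each atom, we get
\begin{equation}
\label{eq:f}
\begin{aligned}
 \Ex(f\mid\cF_\tau)&=h(X_{i+m}\mid\cF_\tau)-h(X_i\mid\cF_\tau)\\
 &\ge h_m-4\,\Ex(L\mid\cF_\tau)-2.
\end{aligned}
\end{equation}

Unless $r+\tau-\tau_0>R$, which has probability $O(1/R)$, the vertex $X_i$ is
the one at distance $i$ from $o$ on the path to $v_\tau$. So $A$ differs from
some $A'\in\cF_\tau$ by an event of probability $O(1/R)$. By concavity of
entropy, the expectation in the lemma is at least
$\Ex(\one_Af)\ge\Ex(\one_{A'}f)-O(m/R)$. We conclude by \eqref{eq:f}.
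\end{proof}

\subsection*{Proof of Proposition \ref{prop:entropy}}
Put $\kappa=\liminf h_m/m\le1$. For $s$ tending to infinity along a suitable
sequence, choose a reduced walk, depending on $s$, such that
$H(X_s)\le\kappa s+o(s)$. Put $s'=\lfloor2s/5\rfloor$ and $s''=\lceil s/2\rceil$.

\subsection*{Step 1}
We show that the deep part of $X$ is nearly independent of $\cF_s$. The
distance $|v_s|$ is at most the number of $1$'s among $d_0,\dots,d_{s-1}$, which
is binomial with mean $s/3$. So $\Ex\max(|v_s|-s',0)\to0$, and Lemma
\ref{lem:local} gives
\[
 H(X_s\mid X_{s'},\cF_s)\ge\kappa(s-s')-o(s).
\]
On the other hand $H(X_s\mid X_{s'})\le H(X_s)-h_{s'}\le\kappa(s-s')+o(s)$.
Therefore
\begin{equation}
\label{eq:IX}
 I(X_s;\cF_s\mid X_{s'})=o(s).
\end{equation}

\subsection*{Step 2}
We now use the recurrence. By \eqref{eq:rho}, we have
$X(t+1)=D\widetilde U(t)X(t)$, where
\[
 \widetilde U(t)=\big(D^{-1}K(t+1)D\big)\,U(t)\,K(t)^{-1}.
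\]
As $K\equiv1\pmod9$, this matrix lies in $\GL_2(\bZ_3[t])$ and is congruent to
$U(t)$ modulo $3$. Put $\Phi(t)=\widetilde U(0)^{-1}\widetilde U(t)$ and
\[
 Z=\Phi(t)X(t)=g_0X(t+1),\quad\text{where}\quad g_0=\widetilde U(0)^{-1}D^{-1}.
\]
The vertex $Z_i=[Z]_i$ is within distance $1$ of $g_0[X(t+1)]_i$. The
translation $t\mapsto t+1$ preserves both Haar measure and $\cF_s$. So
\eqref{eq:close} and \eqref{eq:IX} yield
\begin{equation}
\label{eq:IZ}
 I(Z_s;\cF_s\mid Z_{s'})=o(s).
\end{equation}

Let $\cG_i$ be generated by $X_i$ and $\cF_i$. Since $\cF_i$ determines
$\Phi(t)$ modulo $3^i$, it is also generated by $Z_i$ and $\cF_i$. Fix $m\ge1$.
From now on, averages over $i$ refer to the range $s''\le i\le s-m$. The chain
rule gives
\[
 \sum_i I(X_{i+m};\cF_{i+m}\mid\cG_i)
 \le\sum_i I(X_{i+m};\cF_s\mid X_i)
 \le m\,I(X_s;\cF_s\mid X_{s'}),
\]
and likewise for $Z$. By \eqref{eq:IX} and \eqref{eq:IZ}, the average of
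\begin{equation}
\label{eq:small}
 I(X_{i+m};\cF_{i+m}\mid\cG_i)+I(Z_{i+m};\cF_{i+m}\mid\cG_i)
\end{equation}
thus tends to $0$ as $s\to\infty$.

\subsection*{Step 3}
We show that $\cG_i$ often fails to determine the next digit $d_i$. Let
$\Omega$ be the event $X\in\bZ_3$. It is determined by $X_1$, and
$\Prob(\Omega)\ge1/3$ by Lemma~\ref{lem:return}. Conditioned on $\Omega$, the
entropy of $\cF_s$ is at least $s-1$, that of $\cF_{s''}$ is at most $s''$,
that of $X_{s'}$ is at most $s'$, and \eqref{eq:IX} still holds. Writing
$H_\Omega$ for entropy under this conditioning, we get
\[
 \sum_{i=s''}^{s-1}H_\Omega(d_i\mid\cG_i)
 \ge H_\Omega(\cF_s\mid X_s,\cF_{s''})
 \ge s-s'-s''-o(s)=\frac{s}{10}-o(s).
\]
So the average of $\Ex(\one_\Omega\,h(d_i\mid\cG_i))$ is at least $1/15-o(1)$.
Since $h(d_i\mid\cG_i)\le1$, the event
$\Omega\cap\{h(d_i\mid\cG_i)\ge1/30\}$ has average probability at least
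$1/30-o(1)$.

\subsection*{Step 4}
Consider an atom of $\cG_i$ contained in $\Omega$. On it, write $X=x_*+3^ix$
and $t=t_*+3^iy$ with constants $x_*,t_*\in\bZ_3$. Since
$\Phi(t)\equiv T^t\pmod3$, the point $\Phi(t)X$ is given on $\bZ_3^2$ by a
convergent power series with coefficients in $\bZ_3$, congruent to $X+t$ modulo
$3$. Taylor's formula then provides constants $z_*\in\bZ_3$ and
$\lambda,\lambda'\in\bZ_3^\times$ with
\[
 Z\equiv z_*+3^i\lambda'(x+\lambda y)\pmod{3^{2i}}.
\]
For large $s$ we have $i\ge m$. So, on this atom, the data $X_{i+m}$,
$\cF_{i+m}$ and $Z_{i+m}$ are equivalent to $x$, $y$ and $x+\lambda y$ modulo
$3^m$, and $d_i$ is equivalent to $y$ modulo $3$.

Let $A_i\in\cG_i$ be the event $h(X_{i+m}\mid\cG_i)\ge m-1$. By Lemma
\ref{lem:cyclic}, Step 3, and Markov's inequality applied to \eqref{eq:small},
its average probability is at least $1/30-o(1)$. Since $|v_i|\le i$, we may
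apply Lemma \ref{lem:local} with $j=i$ to the complement of $A_i$. This gives
\[
 H(X_{i+m}\mid X_i)\ge H(X_{i+m}\mid\cG_i)
 \ge\Prob(A_i)(m-1)+(1-\Prob(A_i))h_m-O(\sqrt m).
\]
The sum over $i$ of the left side is at most
$m(H(X_s)-h_{s''})\le m(\kappa s/2+o(s))$. So its average is at most
$\kappa m+o(1)$. We let $s\to\infty$, then divide by $m$ and let $m\to\infty$.
The result is $\kappa\ge\kappa+(1-\kappa)/30$, hence $\kappa=1$. \qed

\section{Proof of the main result}
\label{sec:proof}

We return to the matrix $U\in\cU$ for which $DU=M$, and to the reduced walk
$v_k(t)=P_k(t)o$. A symmetry of Lambert's fraction identifies its digits.

\begin{lemma}
\label{lem:digits}
For this choice of $U$, we have $e_j=0$ for all $j\ge0$, and $w_n=v_k(n)$
whenever $0\le n<3^k$.
\end{lemma}

\begin{proof}
For any $U\in\cU$, define $W_n$ for $n\in\bZ$ by $W_0=1$ and
$W_{n+1}=DU(n)W_n$, and put $x_n=W_n^{-1}o$. We have $x_n=x_{n+2}$ if and only
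if $DU(n+1)D$ fixes $o$. By \eqref{eq:U}, this means that $n\equiv e\pmod 3$.

Call $U$ \emph{symmetric} if $\dist(x_l,x_n)=\dist(x_{-1-l},x_{-1-n})$ for all
$l,n\in\bZ$. In that case $x_e=x_{e+2}$ implies $x_{-3-e}=x_{-1-e}$, so
$e=0$. By \eqref{eq:renorm}, the sequence attached to $U'$ is then
$x'_n=G_0^{-1}x_{3n}$. As $x_{-1-3n}=x_{3(-1-n)}$, the matrix $U'$ is symmetric
too.

For Lambert's fraction we have $DU(n)=\iota\,T^{-2n-1}$, where $\iota$ is the
involution $x\mapsto z^2/x$. For $l<n$, it follows that
$\dist(x_l,x_n)=|g_{l,n}o|$ with
\[
 g_{l,n}=\iota\,T^{-(2n-1)}\,\iota\,T^{-(2n-3)}\cdots T^{-(2l+3)}\,\iota
\]
(and $g_{l,l+1}=\iota$). Since $g_{-1-n,-1-l}=g_{l,n}^{-1}$, this $U$ is
symmetric, and all $e_j$ vanish. So the $d_j$ are the usual ternary digits, and
$P_k(0)$ fixes $o$. Finally \eqref{eq:shift} gives $P_k(n)=W_nP_k(0)$ for
$0\le n<3^k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
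The first assertion follows from Lemma \ref{lem:digits}, because the walk moves
only at digits equal to $1$.

Let $r$ be the distance from $v_k$ to $[o,X)$. Given $v_k$ and $r$, there are
at most $3^{k-|v_k|+r+1}$ possibilities for $X_k$. By Lemma \ref{lem:return} we
have $\Ex\,r\ll1$, so $H(r)\ll1$ by \eqref{eq:gibbs}. Hence
$H(X_k)\le H(v_k)+k-\Ex|v_k|+O(1)$. Proposition \ref{prop:entropy} and Lemma
\ref{lem:escape} now give
\begin{equation}
\label{eq:vk}
 H(v_k)\ge\Ex|v_k|-o(k)
 \quad\text{and}\quad
 \Ex|v_k|\gg k.
\end{equation}

Take $k=\lfloor\log_3N-\sqrt{\log N}\rfloor$, and let $N'\sim N$ be the largest
multiple of $3^k$ not exceeding $N$. Conditioned on $n\le N'$, the vertex
$v_k(n)$ has the law of $v_k$. By Lemma \ref{lem:digits}, we have
$\dist(w_n,v_k(n))\ll\sqrt{\log N}$ and $|w_n|\ll\log N$ for all $n\le N$. Thus
$\Ex|w_n|=\Ex|v_k|+o(k)$. By \eqref{eq:close} and concavity, we also get
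$H(w_n)\ge H(v_k)-o(k)$. The theorem follows from \eqref{eq:vk}.
\end{proof}

\section{Fractions with a given denominator}
\label{sec:fractions}

For a word $u$ of positive integers, let $|u|$ be its length and let $q(u)$ be
the denominator of $[0,u]$, with $q(u)=1$ for the empty word. Each rational
number comes from at most two words, and reversing $u$ does not change $q(u)$.
Writing $|J|$ for the length of an interval $J$, we have the standard estimates
\[
\begin{gathered}
 q(uv)\ge q(u)q(v),\qquad |u|\le3\log q(u)+1,\\
 \tfrac12q(u)^{-2}\le|J(u)|\le q(u)^{-2},\qquad
 |J(uv)|\le2|J(u)|\,|J(v)|.
\end{gathered}
\]
Fix a non-empty word $B$, and let $\varphi(u)$ be the number of occurrences of
$B$ in $u$ minus $\mu(B)|u|$. Then
\begin{equation}
\label{eq:phi}
 |\varphi(u)|\le|u|
 \quad\text{and}\quad
 |\varphi(uv)-\varphi(u)-\varphi(v)|\le|B|.
\end{equation}
Given $\epsilon>0$, we call $u$ \emph{atypical} if
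$|\varphi(u)|>\epsilon\log q(u)$ or $|u|<\frac18\log q(u)$.

\begin{lemma}
\label{lem:count}
There exists $\delta>0$ such that, for each $q\ge1$, the number of atypical
words $u$ with $q(u)=q$ is $O(q^{1-\delta})$. Here $\delta$ and the implied
constant depend only on $B$ and $\epsilon$.
\end{lemma}

\begin{proof}
We begin with a known large deviation bound (see \cite{KPW}): for each
$\eta>0$, there exists $c>0$ such that
\begin{equation}
\label{eq:LD}
 \sum_{|v|=k,\ |\varphi(v)|\ge\eta k}|J(v)|\ll e^{-ck}.
\end{equation}
Here is a short proof. For an integer $k_0\ge1$, put $\theta=3/(\eta k_0)$ and
\[
 Y_k=2e^{\theta|B|}\sum_{|v|=k}|J(v)|\,e^{\theta(|\varphi(v)|-\eta k)}.
\]
Then $Y_{k+l}\le Y_kY_l$. By the ergodic theorem for the Gauss map and
dominated convergence, $Y_{k_0}\to2e^{-3}$ as $k_0\to\infty$. We fix $k_0$ with
$Y_{k_0}<1$. Then $Y_k$ decays exponentially, which proves \eqref{eq:LD}.

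We may assume that $q$ is large. If $q(u)=q$, write $u=u_1au_2$, where $u_1$ is
the longest prefix with $q(u_1)\le\sqrt q$ and $a$ is a letter. Then
$q(u_2)<\sqrt q$.

Suppose that $|\varphi(u)|>\epsilon\log q$. By \eqref{eq:phi}, one of the words
$v\in\{u_1,u_2\}$ has $|\varphi(v)|\ge(\epsilon/3)\log q$. So
$|v|\ge(\epsilon/3)\log q$ and $|\varphi(v)|\ge(\epsilon/6)|v|$. Since
$q|J(v)|\ge1/2$, at most $2(q|J(v)|+1)\le6q|J(v)|$ words with denominator $q$
begin with a given $v$. By reversal, at most $12q|J(v)|$ end with $v$. Summing
over $v$ and using \eqref{eq:LD}, we get the required bound for these words.

Suppose now that $|u|<\frac18\log q$. We have $q=q(u_1)q(au_2)+q'q(u_2)$, where
$q'$ depends only on $u_1$ and is prime to $q(u_1)$. Given $u_1$, this leaves
at most $2\sqrt q/q(u_1)$ values for $q(u_2)$. Each of them determines
$[0,au_2]=q(u_2)/q(au_2)$. So the number of such $u$ is at most
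\[
 \sum_{u_1}\frac{4\sqrt q}{q(u_1)}
 \le4q^{3/4}\sum_{u_1}q(u_1)^{-3/2}
 \le4q^{3/4}\sum_{j\le(\log q)/8}\zeta(3/2)^j\ll q^{7/8},
\]
because $\zeta(3/2)<e$.
\end{proof}

\section{The real continued fraction}
\label{sec:cf}

Put $\xi=z\coth z=[a_0,a_1,\dots]$. This number is irrational, by the classical
criterion of Lambert and Legendre. From now on, implied constants may depend on
$b$.

Let $b_n=1$ for even $n$ and $b_n=|b|$ for odd $n$. Since
\[
 b_{n+1}\,M(n)(x/b_n)=\frac{\pm3}{x-b_n(2n+1)},
\]
the homography $x\mapsto b_nW_n(x)$ is given by an integer matrix of
determinant $\pm3^n$. Its Hermite normal form yields
\begin{equation}
\label{eq:hnf}
 b_nW_n(x)=3^{\nu_n}g_n(x)+c_n
\end{equation}
with $g_n\in\GL_2(\bZ)$, $\nu_n\in\bZ$ and $c_n\in\bZ[1/3]$. We are free to add
an integer to $g_n(x)$ and to modify $c_n$ accordingly. This does not affect
\[
 r_n=3^{-\nu_n}\big(b_n(2n+1)-c_n\big)\in\bZ[1/3]/\bZ.
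\]
Let $\Delta_n$ be the denominator of $r_n$, a power of $3$.

The map $x\mapsto b_n(x-2n-1)$ fixes $o$ and sends $w_n$ to the ball
$3^{\nu_n}(\bZ_3-r_n)$. This ball lies at distance $\log_3\Delta_n$ from the
line which joins the ends $0$ and $\infty$ through $o$. Its image under
$x\mapsto b_nz^2/x$ is $w_{n+1}$. So
\begin{equation}
\label{eq:Delta}
 |\nu_n|\le|w_n|,\qquad\log_3\Delta_n\le|w_n|,
\end{equation}
and $w_{n+1}$ is determined by $r_n$, $\nu_n$ and the parity of $n$.

We call $n$ \emph{good} if $n\ge n_0$ and $3^{|w_n|}\le\sqrt n$, where $n_0$ is
a large constant. By the first assertion of Theorem \ref{thm:main} and the law
of large numbers, the good integers have density $1$.

\begin{lemma}
\label{lem:blocks}
There is an increasing function $n\mapsto k(n)$ on the good integers with the
following properties.
\begin{itemize}
\item[(i)] We have $a_{k(n)+1}\ge\sqrt n-2$.
\item[(ii)] If $n<n'$ are good, then $k(n')-k(n)\ll(n'-n)\log n'$.
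\item[(iii)] If $n$ and $n+1$ are good, the word
$u_n=a_{k(n)+2}\cdots a_{k(n+1)}$ satisfies $[0,u_n]\equiv r_n\pmod1$. In
particular $q(u_n)=\Delta_n$.
\end{itemize}
\end{lemma}

\begin{proof}
Put $\lambda_n=W_n^{-1}(\infty)$, so that $\lambda_n\to\xi$. If $x=\xi$, or if
$x=\lambda_{n'}$ with $n'>n$, then $W_n(x)$ is an infinite or finite continued
fraction $2n+1+z^2/(2n+3+\cdots)$. Since $|z^2|\le3$, it lies in $[2n,2n+2]$ for
$n\ge1$.

The points $y_n=W_n(\infty)\in\bP^1(\bQ)$ satisfy $|y_n|\le1$ for all large
$n$. Indeed, if $|y_n-2n-1|\ge3$ for some $n\ge1$, this follows by induction
from $y_{n+1}=z^2/(y_n-2n-1)$. Otherwise the differences $y_n-W_n(\xi)$ are
bounded. They are non-zero since $\xi$ is irrational, and the recurrence
multiplies them at each step by a factor $\gg n^2$ in absolute value, which is
absurd.

Let $n$ be good. We normalize \eqref{eq:hnf} so that $-1\le g_n(\infty)<0$. For
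$x$ as above, we obtain
\[
 g_n(x)\ge3^{-\nu_n}b_n\big(W_n(x)-y_n\big)-1\ge\sqrt n-1>1.
\]
Write $g_n^{-1}(y)=(py+p')/(qy+q')$ with $pq'-p'q=\pm1$ and $q>0$. Then
$p/q=\lambda_n$ and $g_n(\infty)=-q'/q$. If $n_0$ is large, we have $q>1$, and
so $q>q'>0$. By \cite[Theorem~172]{HW}, these conditions and $g_n(\xi)>1$ imply
that $p'/q'$ and $p/q$ are consecutive convergents of $\xi$. Thus there is an
index $k(n)$ such that
\[
 g_n^{-1}(y)=[a_0,\dots,a_{k(n)},y].
\]
In particular $a_{k(n)+1}=\lfloor g_n(\xi)\rfloor$, which proves (i).

Let $n'>n$ be good. Since $g_n(\lambda_{n'})>1$, the denominator of
$\lambda_{n'}$ exceeds $q$. So $k(n')>k(n)$ and
\[
 [a_{k(n)+1},\dots,a_{k(n')}]=g_n(\lambda_{n'})
 \equiv r_n+3^{-\nu_n}b_n\big(W_n(\lambda_{n'})-2n-1\big)\pmod 1.
\]
By \eqref{eq:Delta}, the logarithm of the denominator of the right side is
$O((n'-n)\log n')$. This proves (ii). For $n'=n+1$ the right side is $r_n$,
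which proves (iii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
Fix a word $B$ and $\epsilon>0$, and let $\delta$ be as in Lemma
\ref{lem:count}. Call $r\in\bZ[1/3]/\bZ$ atypical if $r\equiv[0,u]$ for some
atypical word $u$. Choose $n$ uniformly in $\{0,\dots,N-1\}$, and let $A$ be
the event that $r_n$ is atypical.

By \eqref{eq:Delta}, each of $\nu_n$ and $\Delta_n$ takes $O(\log N)$ values.
As $w_{n+1}$ is determined by $r_n$, $\nu_n$ and the parity of $n$, Theorem
\ref{thm:main} gives
\begin{equation}
\label{eq:lower}
 H(r_n)\ge\Ex|w_{n+1}|-o(\log N).
\end{equation}
To bound $H(r_n)$ from above, we give a fraction with denominator $\Delta$ the
weight $\Delta^{\delta-1}$ if it is atypical, and $\Delta^{-1}$ if not. By Lemma
\ref{lem:count}, the total weight for each $\Delta$ is bounded. So
\eqref{eq:gibbs} gives
\begin{equation}
\label{eq:upper}
 H(r_n)\le\Ex\log_3\Delta_n-\delta\,\Ex(\one_A\log_3\Delta_n)+o(\log N).
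\end{equation}
Now $\log_3\Delta_n\le|w_{n+1}|+1$ and $\Ex|w_{n+1}|\gg\log N$. Comparing
\eqref{eq:lower} and \eqref{eq:upper}, we conclude that
\begin{equation}
\label{eq:final}
 \Ex(\one_A\log\Delta_n)=o(\log N)
 \quad\text{and}\quad
 \Ex\log\Delta_n\asymp\log N,
\end{equation}
where the constants in the second estimate do not depend on $B$ or $\epsilon$.

Suppose that $N$ is good. By Lemma \ref{lem:blocks}, the word
$a_1\cdots a_{k(N)}$ consists of the words $u_n$, for $n<N$ with $n$ and $n+1$
good, together with $o(N\log N)$ other letters. By \eqref{eq:final}, the
atypical $u_n$ have total length $o(N\log N)$, and the sum of $\log q(u_n)$
over the remaining $u_n$ is $\asymp N\log N$. Each of the latter satisfies
\[
 |u_n|\ge\tfrac18\log q(u_n)
 \quad\text{and}\quad
 |\varphi(u_n)|\le\epsilon\log q(u_n).
\]
Using \eqref{eq:phi} and Lemma \ref{lem:blocks} (ii), we deduce that
\[
 k(N)\asymp N\log N
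 \quad\text{and}\quad
 |\varphi(a_1\cdots a_{k(N)})|\ll(\epsilon+o(1))\,N\log N.
\]
The next good integer $N'$ is $N+o(N)$, so $k(N')\sim k(N)$ by Lemma
\ref{lem:blocks} (ii). Since $\epsilon$ is arbitrary, it follows that
$\varphi(a_1\cdots a_k)=o(k)$ as $k\to\infty$. This holds for every $B$, so the
continued fraction of $\xi$ is normal.

Finally, let $K_0$ be Khinchin's constant. By normality, for fixed $L$ the mean
of $\log\min(a_j,L)$ over $1\le j\le k$ has a limit, which tends to $\log K_0$
as $L\to\infty$. By Lemma \ref{lem:blocks} (i), we also have
\[
 \sum_{j=1}^{k(N)}\big(\log a_j-\log\min(a_j,L)\big)
 \ge\big(\tfrac12-o(1)\big)N\log N\gg k(N),
\]
with an implied constant independent of $L$. Hence
$\liminf(a_1\cdots a_k)^{1/k}>K_0$.
\end{proof}

\end{document}
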